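\documentclass[11pt]{amsart}
\usepackage[a4paper,textwidth=450pt,textheight=675pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Berg}{\operatorname{Berg}}

\begin{document}
\title{Schur Classes of Tropical Vector Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Kaveh and Manon that the degrees of the Chern classes of a globally generated tropical toric vector bundle form a log-concave sequence. More generally, we show that products of Schur classes of such bundles satisfy the Fulton--Lazarsfeld inequalities and the Hodge index inequality of Ross and Toma. The underlying matroids need not be representable. As an application, the Schubert coefficients of every connected matroid are nonnegative, as conjectured by Berget and Fink.
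\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

By a theorem of A. A. Klyachko \cite{Kly90}, an equivariant vector bundle on a toric variety is a vector space with a compatible family of filtrations, one for each ray of the fan. K. Kaveh and C. Manon \cite{KM24}, and independently B. Khan and D. Maclagan \cite{KhM24}, replaced the vector space by a matroid and the filtrations by flags of flats. The result is called a tropical toric vector bundle. It has Chern classes in the Chow ring of the toric variety, even when it does not come from any vector bundle. The tautological classes of matroids of A. Berget, C. Eur, H. Spink and D. Tseng \cite{BEST23} are examples.

The Chern classes of a globally generated vector bundle obey strong inequalities. W. Fulton and R. Lazarsfeld \cite{FL83} proved that its Schur classes are numerically nonnegative; see also \cite{DPS94}. J. Ross and M. Toma \cite{RT23a,RT23b} proved that they satisfy a Hodge index theorem, and deduced that the numbers $c_i\cdot\alpha^{d-i}$ are log-concave for an ample class $\alpha$. Kaveh and Manon conjectured the same log-concavity for globally generated tropical bundles \cite[Conjecture 1.7]{KM24}. For tautological classes, the question of positivity and log-concavity of Schur classes was raised in \cite{BEST23}. It includes the conjecture of A. Berget and A. Fink \cite{BF22} that the Schubert coefficients of a matroid are nonnegative.

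There are several earlier results in this direction. In \cite{BEST23}, log-concavity is proved for the degrees of tautological Chern classes against the two hyperplane classes of the permutohedral variety, using a tropical model of the projective bundle. M. Larson and E. Partida \cite{LP} proved the hard Lefschetz theorem and the Hodge--Riemann relations for the corresponding projective bundle rings, and obtained results of Bloch--Gieseker type. J. P. Hamre \cite{Ham} proved that the Schubert coefficients of sparse paving matroids are nonnegative. The classical proofs for general Schur classes use degeneracy loci or cones inside bundles, and these are not available for an abstract matroid.

In the first section, we describe the Chern classes of a globally generated tropical bundle by bases of maximal weight. In the second section, we prove the Hodge--Riemann relations for the rings of fiber products of projective bundles. In the last section, we apply them to the $r$-fold fiber product, where $r$ is the rank. After multiplication by their Vandermonde determinant, the $r$ hyperplane classes behave as Chern roots, and the determinant itself is a primitive class. This replaces the degeneracy loci.

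Throughout, $X$ is a smooth projective toric variety with fan $\Sigma$.

\begin{theorem}\label{A}
Let $d=\dim X$, let $\E$ be a globally generated tropical toric vector bundle on $X$, and let $\alpha$ be a nef divisor class. Then the numbers $a_i=\deg\bigl(c_i(\E)\,\alpha^{d-i}\bigr)$ are nonnegative, and
$$a_i^2\geq a_{i-1}a_{i+1}\qquad\text{for }0<i<d.$$
\end{theorem}

This is the conjecture of Kaveh and Manon, without their assumption that the rank is at most $d$. For a partition $\lambda$, let $s_\lambda(\E)$ be the Schur polynomial in the Chern roots, so that $s_{(1^i)}=c_i$. In the next statement, $\Delta$ may be $\Sigma$ itself or a Bergman fan contained in $\Sigma$; see Section \ref{fans}.

\begin{theorem}\label{B}
Let $\Delta\subseteq\Sigma$ be a Lefschetz subfan of dimension $d$. Let $\E_1,\dots,\E_p$ be globally generated tropical toric vector bundles on $X$, let $\lambda^1,\dots,\lambda^p$ be partitions, and let $\alpha_1,\dots,\alpha_q$ be nef divisor classes on $X$. Put
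$$\Omega=s_{\lambda^1}(\E_1)\cdots s_{\lambda^p}(\E_p)\,\alpha_1\cdots\alpha_q .$$
\begin{enumerate}
\item If $\Omega$ has degree $d$, then $\deg_\Delta(\Omega)\geq0$.
\item If $\Omega$ has degree $d-2$, then the quadratic form $\beta\mapsto\deg_\Delta(\Omega\beta^2)$ on divisor classes has at most one positive eigenvalue.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C}
Theorems \ref{A} and \ref{B} hold for the tautological classes $\mathcal S_M^\vee$ and $\mathcal Q_M$ of arbitrary matroids. In particular, the Schubert coefficients of every connected matroid are nonnegative.
\end{corollary}

\begin{remark}
Kaveh and Manon also propose a notion of nef tropical bundle, defined by restriction to invariant curves. We make no claim about those bundles. Global generation is what makes the function $\zeta$ of Section \ref{relation} convex.
\end{remark}

\section{Tropical Vector Bundles}

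In this section, we collect the results from Hodge theory that we use and recall the definition of a tropical bundle. All rings have real coefficients, and all fans are rational.

\subsection{K\"ahler Algebras}

\begin{definition}
A \emph{K\"ahler algebra} of degree $n$ is a finite dimensional commutative graded algebra $A=A^0\oplus\dots\oplus A^n$, with an isomorphism $\deg:A^n\to\R$ and a nonempty open convex cone $\K\subseteq A^1$, such that for all $\ell\in\K$ and $k\leq n/2$:
\begin{itemize}
\item the pairing $A^k\times A^{n-k}\to\R$ is perfect (Poincar\'e duality);
\item $\ell^{n-2k}:A^k\to A^{n-k}$ is bijective (hard Lefschetz);
\item $(-1)^k\deg(a^2\ell^{n-2k})>0$ for all nonzero $a\in A^k$ with $a\ell^{n-2k+1}=0$ (Hodge--Riemann).
\end{itemize}
Elements of the closure of $\K$ are called \emph{nef}.
\end{definition}

If the cohomology of a smooth complex projective variety is spanned by algebraic classes, it is a K\"ahler algebra for the ample cone.

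The \emph{weight filtration} of a nilpotent operator $\ell$ is the unique finite increasing filtration $W$ such that $\ell W_j\subseteq W_{j-2}$ and $\ell^j:\operatorname{gr}^W_j\to\operatorname{gr}^W_{-j}$ is bijective for all $j\geq0$. We need three facts.
\begin{enumerate}
\item[(K1)] The tensor product of two K\"ahler algebras is a K\"ahler algebra for the sum of the two cones. See \cite[Section 7]{AHK18}.
\item[(K2)] Let $\ell_0,\dots,\ell_{n-2k}\in\K$ and $a\in A^k$. If $a\ell_0\ell_1\cdots\ell_{n-2k}=0$, then
$$(-1)^k\deg(a^2\ell_1\cdots\ell_{n-2k})\geq0 .$$
These are the mixed Hodge--Riemann relations of \cite{Cat08}.
\item[(K3)] Let $\ell_1,\dots,\ell_s$ be nef. Then multiplication by $\sum t_i\ell_i$ has the same weight filtration $W$ for all $t_1,\dots,t_s>0$. In particular, $\ell_iW_j\subseteq W_{j-2}$ for every $i$.
\end{enumerate}
The last fact is the theorem of Cattani and Kaplan \cite[Theorem 3.3]{CK82} on the faces of the cone of a nilpotent orbit. It applies because a K\"ahler algebra is a polarized Hodge--Lefschetz module of Hodge--Tate type, so that $\ell_1,\dots,\ell_s$ together with one element of $\K$ define a nilpotent orbit \cite{CKS86}, \cite[Section 3]{Cat08}.

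\subsection{Lefschetz Fans}\label{fans}

The Chow ring $A(\Gamma)$ of a simplicial fan $\Gamma$ is the ring of continuous functions on its support $|\Gamma|$ that are polynomial on each cone, modulo the ideal generated by linear functions. The space $A^k(\Gamma)$ is spanned by the classes $[\tau]$ of the $k$-dimensional cones. For $\Gamma=\Sigma$ it is the Chow ring of $X$: a piecewise linear function $f$ corresponds to $\sum_\rho f(v_\rho)D_\rho$, where $v_\rho$ is the primitive generator of the ray $\rho$. Convex functions correspond to nef classes.

We use the Lefschetz fans of \cite{ADH23}. Such a fan has a positive top-dimensional Minkowski weight, unique up to scaling, which defines the degree map. Its Chow ring, and those of all its stars, satisfy Poincar\'e duality, hard Lefschetz and the Hodge--Riemann relations for strictly convex functions. All our fans are subfans of projective simplicial fans, so strictly convex functions exist. Restrictions of convex functions on the ambient space are nef. For such fans, the following holds by \cite{AHK18} and \cite[Theorem 1.6 and Section 5]{ADH23}.
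\begin{enumerate}
\item[(L)] Projective simplicial fans and Bergman fans of loopless matroids are Lefschetz. A product of Lefschetz fans is Lefschetz. A fan with the same support as a Lefschetz fan is Lefschetz.
\end{enumerate}

If $V$ is the support of a fan, we write $A(V)$ for the direct limit of the rings $A(\Gamma)$ with $|\Gamma|=V$. A rational linear map sending $V$ into $V'$ induces a pullback $A(V')\to A(V)$. Degrees are unchanged by refinement, so they are defined on $A(V)$.

\subsection{Global Generation}

Let $M$ be a loopless matroid of rank $r$ on a finite set $S$. Its Bergman fan $\Berg(M)\subseteq\R^S$ consists of the $y$ whose minimum on each circuit is attained at least twice. It has dimension $r$. Fixing $s_0\in S$, we have
$$\Berg(M)=\Berg_0(M)\times\R(1,\dots,1),\qquad \Berg_0(M)=\Berg(M)\cap\{y_{s_0}=0\}.$$

For $x\in\R^S$, a basis $B$ is \emph{$x$-maximal} if it maximizes $\sum_{s\in B}x_s$. The multiset $\{x_s:s\in B\}$ is the same for all such bases. We write it as
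$$w_1^M(x)\geq\dots\geq w^M_r(x).$$
These are continuous piecewise linear functions. If the coordinates of $x$ are distinct, the $x$-maximal basis is unique, and it contains $s$ if and only if $s$ is not in the closure of $\{t:x_t>x_s\}$.

The $y$-maximal bases are the bases of the matroid
$$M_y=\bigoplus_{c\in\R}\ \bigl(M|\{s:y_s\geq c\}\bigr)\big/\{s:y_s>c\}.$$
For $y\in\Berg(M)$, this matroid is loopless, and the tangent cone of $\Berg(M)$ at $y$ is $\Berg(M_y)$. For $y$ outside a union of cones of dimension less than $r$, it is a direct sum of matroids of rank one \cite{AK06}.

\begin{definition}[\cite{KM24}]
Let $N$ be the lattice of $\Sigma$. A \emph{tropical toric vector bundle} $\E$ of rank $r$ on $X$ is a matroid $M$ as above with a map $\Phi:N_\R\to\Berg(M)$ satisfying the following condition. For each maximal cone $\sigma$ there is a basis $B$ such that on $\sigma$:
\begin{itemize}
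\item the coordinates $\Phi_b$, $b\in B$, are integral linear functions;
\item for $e\notin B$, $\Phi_e$ is the minimum of the $\Phi_b$ with $b\in B$ in the fundamental circuit of $e$.
\end{itemize}
Let $u(\sigma)$ be the multiset of these $r$ linear functions. The Chern class $c_i(\E)\in A^i(\Sigma)$ is given on $\sigma$ by the $i$th elementary symmetric function of $u(\sigma)$.
\end{definition}

The basis $B$ is $\Phi(x)$-maximal for $x\in\sigma$, and each $\Phi_e$ is concave on each cone. For $e\in S$, let $P_e$ be the polytope of linear functions $u$ with $u(v_\rho)\leq\Phi_e(v_\rho)$ for all rays $\rho$. We use the criterion for global generation from \cite{KM24}, which extends that of \cite{DJS18}: the bundle $\E$ is \emph{globally generated} if for every maximal cone $\sigma$ there is a basis $B_\sigma$ and an indexing $u(\sigma)=\{u_{\sigma,b}:b\in B_\sigma\}$ with $u_{\sigma,b}\in P_b$.

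\begin{definition}
A \emph{presentation} of classes $c_i\in A^i(\Sigma)$, $1\leq i\leq r$, is a loopless matroid $M$ of rank $r$ on a set $S$ and an integral linear map $u:N_\R\to\R^S$, such that $c_i$ is represented by the $i$th elementary symmetric function of $w^M_1\circ u,\dots,w^M_r\circ u$.
\end{definition}

\begin{proposition}\label{pres}
The Chern classes of a globally generated tropical toric vector bundle have a presentation.
\end{proposition}

\begin{proof}
Let $S'$ be the set of pairs $(\sigma,b)$ with $\sigma$ maximal and $b\in B_\sigma$. Define a matroid $M'$ on $S'$ by giving each subset the rank of its image under $(\sigma,b)\mapsto b$. It is loopless of rank $r$. Let $u=(u_{\sigma,b}):N_\R\to\R^{S'}$.

Since $u_{\sigma,b}\leq\Phi_b$ on all rays and $\Phi_b$ is concave on each cone, we have $u_{\sigma,b}\leq\Phi_b$ everywhere. Let $x\in\sigma$. The $u(x)$-weight of a basis of $M'$ is at most the $\Phi(x)$-weight of its image, which is at most $\sum_{b\in B_\sigma}u_{\sigma,b}(x)$. Hence $\{\sigma\}\times B_\sigma$ is $u(x)$-maximal, and the numbers $w_j^{M'}(u(x))$ are the values of $u(\sigma)$ at $x$.
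\end{proof}

This is the only consequence of global generation that we use.

\begin{example}
A presentation of rank one is a finite set of integral linear functions $u_s$, and $c_1=\max_s u_s$ is the nef class of their convex hull. For such bundles, Theorem \ref{B} amounts to the nonnegativity of mixed volumes and the Alexandrov--Fenchel inequality.
\end{example}

\section{Projective Bundles}

We model a projective bundle by the product of the base with a Bergman fan, following \cite{BEST23}. For tautological classes, results of the kind proved in this section are due to Larson and Partida \cite{LP}. We give short proofs of the statements we need.

\subsection{The Projective Bundle Relation}\label{relation}

Let $M$ be a loopless matroid of rank $r\geq1$ on $S$. On $V_M=\R^S\times\Berg(M)$, with coordinates $(x,y)$, define
$$\zeta(x,y)=\max_{s\in S}\,(x_s-y_s),\qquad R_M(x,y)=\prod_{j=1}^r\bigl(\zeta(x,y)-w_j^M(x)\bigr).$$
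The function $\zeta$ is the restriction of a convex function on $\R^S\times\R^S$.

\begin{proposition}\label{rel}
The class of $R_M$ in $A(V_M)$ is zero.
\end{proposition}

\begin{proof}
First suppose that $M$ is a direct sum of matroids of rank one, on sets $S_1,\dots,S_r$. Choose $s_j\in S_j$ and put $m_j=\max_{s\in S_j}x_s$. At each point, the $w_j^M$ are a permutation of the $m_j$. Since $y$ is constant on each $S_j$, we have $\zeta=\max_j(m_j-y_{s_j})$. Thus $\prod_j(\zeta-m_j+y_{s_j})$ is the zero function. It is congruent to $R_M$ modulo linear functions, which settles this case.

We now use induction on $m=|S|$. If $m=r$, we are in the previous case, so assume $m>r$. By (L), there is a Lefschetz fan $\Gamma$ with support $V_M$ such that $\zeta$ and the $w^M_j$ are linear on each cone. It has dimension $m+r$. By Poincar\'e duality, it suffices to show that $\deg(R_M\cdot[\tau])=0$ for every cone $\tau$ of dimension $m$.

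For $(x,y)\in V_M$, put
$$T=\{s\in S:x_s-y_s=\zeta(x,y)\}.$$
If $T=S$, then $x-y\in\R(1,\dots,1)$. So the points at which $T=S$ and $M_y$ is not a sum of matroids of rank one form a set of dimension at most $r<m$. Fix a point $(x,y)$ in the relative interior of $\tau$ and outside this set, and put $M'=M_y|T$. Either $|T|<m$, or $M'$ is a sum of matroids of rank one. In both cases the proposition holds for $M'$.

The tangent cone of $V_M$ at $(x,y)$ is $V'=\R^S\times\Berg(M_y)$, with coordinates $(x',y')$. Let $\zeta'$ and $w'_j$ be the directional derivatives of $\zeta$ and $w_j^M$ at $(x,y)$. They are piecewise linear functions on $V'$. We claim that
\begin{equation}\label{local}
\prod_{j=1}^r(\zeta'-w_j')=0\quad\text{in }A(V').
\end{equation}

We have $\zeta'=\max_{s\in T}(x'_s-y'_s)$. For general $x'$, the numbers $w'_j$ are the $x'_s$ with $s$ in the $(x+\varepsilon x')$-maximal basis $B$ of $M$, where $\varepsilon>0$ is small. Let $B'$ be the $x'$-maximal basis of $M'$. We check that $B'\subseteq B$. After adding a constant to the coordinates of $y$, we may assume $\zeta(x,y)=0$. Then $y_t\geq x_t$ for all $t$, with equality exactly on $T$. Let $s\in B'$ and $c=x_s=y_s$. By the description of $M_y$, the element $s$ is not in the closure in $M$ of
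$$\{t:y_t>c\}\ \cup\ \{t\in T:y_t=c,\ x'_t>x'_s\}.$$
This set contains
$$\{t:x_t>c\}\ \cup\ \{t:x_t=c,\ x'_t>x'_s\}.$$
Hence $s\in B$.

It follows that $\prod_j\bigl(z-w_j^{M'}(x'|_T)\bigr)$ divides $\prod_j(z-w'_j)$ for general $x'$. Both are monic polynomials in $z$ whose coefficients are continuous piecewise polynomial functions. Division with remainder in this ring therefore leaves remainder zero. Setting $z=\zeta'$, we see that the product in \eqref{local} is a multiple of the pullback of $R_{M'}$ along the coordinate projection $V'\to V_{M'}$. This proves \eqref{local}.

Finally, the support of the star of $\tau$ is the quotient of $V'$ by the span of $\tau$. Up to a positive factor, $\deg(R_M\cdot[\tau])$ is the degree of the restriction of $R_M$ to this star. That restriction is the pullback of \eqref{local} along a linear section of the quotient map, so its degree is zero.
\end{proof}

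\subsection{Hodge--Riemann Relations}

Let $(A,\K)$ be a K\"ahler algebra of degree $d$. A \emph{formal bundle} $E$ of rank $r\geq1$ is a sequence of classes $c_i(E)\in A^i$, $0\leq i\leq r$, with $c_0=1$. Put
$$p_E(z)=\sum_{i=0}^r(-1)^ic_i(E)z^{r-i}.$$
For formal bundles $E_1,\dots,E_k$ of ranks $r_1,\dots,r_k$, define
$$A[E_1,\dots,E_k]=A[\zeta_1,\dots,\zeta_k]\big/\bigl(p_{E_1}(\zeta_1),\dots,p_{E_k}(\zeta_k)\bigr).$$
This is a free $A$-module on the monomials $\prod\zeta_i^{e_i}$ with $0\leq e_i<r_i$. Its top degree is $d+\sum(r_i-1)$, and we normalize the degree map by
\begin{equation}\label{degree}
\deg\Bigl(a\prod_i\zeta_i^{r_i-1}\Bigr)=\deg(a),\qquad a\in A^d.
\end{equation}
It satisfies Poincar\'e duality, because on adjoining one variable the pairing is block triangular with respect to the powers of that variable.

\begin{definition}
A set of formal bundles on $(A,\K)$ is \emph{positive} if, for every list $E_1,\dots,E_k$ of its members, with repetitions allowed, $A[E_1,\dots,E_k]$ is a K\"ahler algebra for the cone $\K+\sum_i\R_{>0}\zeta_i$.
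\end{definition}

\begin{example}\label{classical}
Let $Y$ be a smooth complex projective variety whose cohomology is spanned by algebraic classes. The globally generated vector bundles on $Y$ form a positive set. Indeed, the ring above is the cohomology of the fiber product of their projective bundles of quotient lines, and the cone consists of ample classes.
\end{example}

\begin{remark}\label{product}
By (K1), the union of a positive set on $A$ and a positive set on $A'$ is positive on $A\otimes A'$.
\end{remark}

\begin{theorem}\label{HR}
Let $\Delta\subseteq\Sigma$ be a Lefschetz subfan, let $A=A(\Delta)$, and let $\K$ be the image in $A^1$ of the ample cone of $X$. The restrictions to $\Delta$ of the formal bundles on $X$ that have a presentation form a positive set.
\end{theorem}

\begin{proof}
Let $E_i$ have the presentation $(M_i,u_i)$, for $1\leq i\leq k$. Put $B=A[E_1,\dots,E_k]$, and let $n$ be its top degree. Consider
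$$V=|\Delta|\times F,\qquad F=\prod_{i=1}^k\Berg_0(M_i).$$
The linear map $(x,y_1,\dots,y_k)\mapsto(u_i(x),y_i)$ sends $V$ into $V_{M_i}$. Let $\zeta_i$ also denote the pullback of $\zeta$ along this map. Proposition \ref{rel} gives $p_{E_i}(\zeta_i)=0$ in $A(V)$. Choose a fan $\Gamma$ with support $V$, contained in a projective simplicial fan and refining the product fan, so fine that these classes and relations are defined on it. By (L), $H=A(\Gamma)$ is a K\"ahler algebra of degree $n$. We obtain a homomorphism $B\to H$ that sends $\K$ and the $\zeta_i$ to nef classes.

This homomorphism preserves degrees. Indeed, let $a\in A^d$, where $d=\dim\Delta$. The intersection of $a$ with the tropical cycle $V$ is $\deg(a)$ times $\{0\}\times F$; see \cite{AR10}. On $\{0\}\times F$ we have $\zeta_i=-\min_s(y_i)_s$. This is the class denoted $\alpha$ in \cite{AHK18}, whose $(r_i-1)$st power has degree one on $\Berg_0(M_i)$. So \eqref{degree} holds in $H$. Since $B$ satisfies Poincar\'e duality, $B\to H$ is injective, and $H=B\oplus B^\perp$ as $B$-modules.

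We next prove hard Lefschetz for $B$. Let $\ell\in\K+\sum\R_{>0}\zeta_i$. Since $\K$ is open, $\ell$ is a combination with positive coefficients of classes that span $B^1$ and are nef in $H$. Let $W$ be the weight filtration of $\ell$ on $B$. It is induced from the weight filtration on $H$, because $B$ is a direct summand. By (K3), $B^1\cdot W_j\subseteq W_{j-2}$. Also $W_n=B$, since $\ell^{n+1}=0$. As $B$ is generated in degree one, we get $B^i\subseteq W_{n-2i}$, that is,
$$W'_j:=\bigoplus_{n-2i\leq j}B^i\ \subseteq\ W_j\qquad\text{for all }j.$$
The definition of $W$ gives $\dim W_j+\dim W_{-j-1}=\dim B$. Poincar\'e duality gives the same identity for $W'$. Hence $W=W'$, which is hard Lefschetz for $\ell$. This step can also be seen as a case of the decomposition theorem of \cite{AHL}.

It follows that the forms $\deg(ab\,\ell^{n-2i})$ on the spaces $B^i$ are nondegenerate on the whole cone, so their signatures do not depend on $\ell$. Given hard Lefschetz, these signatures determine whether the Hodge--Riemann relations hold. It is therefore enough to check one class. Take $\ell=\alpha+\sum\xi_i$, where $\alpha\in\K$ and $\xi_i=\varepsilon\zeta_i$. The relations of $B$ become
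$$\sum_j(-\varepsilon)^jc_j(E_i)\,\xi_i^{r_i-j}=0 .$$
Rescale the degree map by a positive factor so that \eqref{degree} holds with $\xi_i$ in place of $\zeta_i$. As $\varepsilon\to0$, the structure constants tend to those of $A\otimes\bigotimes_i\R[\xi_i]/(\xi_i^{r_i})$. In this algebra $\ell$ satisfies hard Lefschetz and the Hodge--Riemann relations, by (K1). These conditions are open, so they hold in $B$ for small $\varepsilon>0$.
\end{proof}

\section{Schur Classes}

In the first two subsections, $(A,\K)$ is any K\"ahler algebra of degree $d$, and $E_1,\dots,E_p$ are members of a positive set, of ranks $r_1,\dots,r_p$.

\subsection{Chern Roots}

Introduce variables $z_{j,a}$ for $1\leq j\leq p$ and $1\leq a\leq r_j$. The group $G=\prod_j\mathfrak S_{r_j}$ permutes them. For a $G$-invariant polynomial $P\in A[z]$, let $P(E)\in A$ be obtained by replacing the $i$th elementary symmetric function of $z_{j,1},\dots,z_{j,r_j}$ by $c_i(E_j)$.

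Call a linear form $\alpha+\sum t_{j,a}z_{j,a}$ \emph{nonnegative} if $\alpha\in A^1$ is nef and all $t_{j,a}\geq0$.

\begin{proposition}\label{roots}
Let $P$ be the product of a $G$-invariant multiset of nonnegative linear forms.
\begin{enumerate}
\item If $P$ has degree $d$, then $\deg P(E)\geq0$.
\item If $P$ has degree $d-2$, then the form $\beta\mapsto\deg(P(E)\beta^2)$ on $A^1$ has at most one positive eigenvalue.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the ring $A[E_1,\dots,E_1,\dots,E_p,\dots,E_p]$, where $E_j$ is repeated $r_j$ times, and call its generators $\zeta_{j,a}$. Put
$$D=\prod_{j}\prod_{a<b}(\zeta_{j,a}-\zeta_{j,b})\in B^k,\qquad k=\sum_j\binom{r_j}{2}.$$
By positivity, $B$ is a K\"ahler algebra of degree $d+2k$. We use two identities, familiar from the comparison of abelian and nonabelian quotients \cite{ES89,Mar00}:
\begin{align}
D\cdot f(\zeta)&=D\cdot f(E)&&\text{for $G$-invariant }f\in A[z],\label{one}\\
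\deg(D^2c)&=(-1)^k\,|G|\,\deg(c)&&\text{for }c\in A^d.\label{two}
\end{align}
For \eqref{one}, note that $p_{E_j}(t)-\prod_a(t-\zeta_{j,a})$ has degree less than $r_j$ in $t$ and vanishes at each $\zeta_{j,a}$. So the Vandermonde matrix of the $\zeta_{j,a}$ annihilates its vector of coefficients. Multiplying by the adjugate matrix shows that $D$ annihilates each coefficient. For \eqref{two}, note that $c\,\zeta_{j,a}^{r_j}=0$. Hence only the monomial $\prod\zeta_{j,a}^{r_j-1}$ of $D^2$ contributes, and its coefficient is $(-1)^k|G|$.

Fix $\alpha\in\K$ and put $\ell=\alpha+\sum z_{j,a}$. Add $\varepsilon\ell$ to each factor of $P$, where $\varepsilon>0$. The multiset of factors stays invariant, and both conclusions are preserved in the limit $\varepsilon\to0$. So we may assume that every factor of $P(\zeta)$ lies in the open cone of $B$, as does $\ell(\zeta)$.

Suppose $P$ has degree $d$. By \eqref{one},
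$$D\,P(\zeta)\,\ell(\zeta)=D\,P(E)\,\ell(E)=0,$$
because $A^{d+1}=0$. Applying (K2) to $D\in B^k$ gives
$$0\leq(-1)^k\deg\bigl(D^2P(\zeta)\bigr)=|G|\deg P(E).$$

Suppose $P$ has degree $d-2$. The classes $\beta\in A^1$ with $\beta P(E)\ell(E)=0$ form a subspace of codimension at most one, since $\dim A^d=1$. For such $\beta$, identity \eqref{one} gives $D\beta\,P(\zeta)\ell(\zeta)=0$. Applying (K2) to $D\beta\in B^{k+1}$ gives
$$0\leq(-1)^{k+1}\deg\bigl(D^2\beta^2P(\zeta)\bigr)=-|G|\deg\bigl(P(E)\beta^2\bigr).$$
So the form is negative semidefinite on this subspace, which proves (2).
\end{proof}

\subsection{Schur Polynomials}

A Schur polynomial is usually not a product of linear forms, but it is the integral of such a product over a Schubert variety. This is a variant of the use of Schubert varieties in \cite{FL83,RT23a}. For a formal bundle $E$ of rank $r$ and $h\in A^1$, write $s_\lambda(E\langle h\rangle)$ for the class defined by $s_\lambda(z_1+h,\dots,z_r+h)$.

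\begin{theorem}\label{schur}
Let $h_1,\dots,h_p,\alpha_1,\dots,\alpha_q\in A^1$ be nef, and put
$$\Omega=\prod_{j=1}^ps_{\lambda^j}(E_j\langle h_j\rangle)\cdot\alpha_1\cdots\alpha_q.$$
If $\Omega$ has degree $d$, then $\deg\Omega\geq0$. If $\Omega$ has degree $d-2$, then the form $\beta\mapsto\deg(\Omega\beta^2)$ on $A^1$ has at most one positive eigenvalue.
\end{theorem}

\begin{proof}
If some $\lambda^j$ has more than $r_j$ rows, then $\Omega=0$. So assume that $\lambda^j$ fits in a rectangle with $r_j$ rows and $l_j\geq1$ columns. We treat one index $j$ and omit it from the notation. The dual Cauchy identity says that
\begin{equation}\label{cauchy}
\prod_{a=1}^r\prod_{b=1}^l(z_a+h+v_b)=\sum_{\mu}s_\mu(z_1+h,\dots,z_r+h)\,s_{\mu^*}(v_1,\dots,v_l).
\end{equation}
Here $\mu$ runs over the partitions in the $r\times l$ rectangle, and $\mu^*$ is the transpose of its complement.

Let $U$ be the tautological subbundle on the Grassmannian of $l$-planes in $\mathbb C^{l+r}$. The classes $s_{\mu^*}(U^\vee)$ form the Schubert basis. Take the Schubert variety dual to $s_{\lambda^*}(U^\vee)$, and let $Y$ be a Bott--Samelson resolution of it. Then $\dim Y=rl-|\lambda|$, the cohomology of $Y$ is spanned by algebraic classes, the pullback of $U^\vee$ is globally generated, and
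$$\int_Ys_{\mu^*}(U^\vee)=\begin{cases}1&\text{if }\mu=\lambda,\\0&\text{otherwise.}\end{cases}$$

Make this choice for every $j$, and put $A'=A\otimes\bigotimes_jH^{2*}(Y_j,\R)$. By Example \ref{classical} and Remark \ref{product}, the $E_j$ and the $U_j^\vee$ belong to a positive set on $A'$. Let $v_{j,b}$ be the variables for $U_j^\vee$. The polynomial
$$P=\alpha_1\cdots\alpha_q\prod_{j,a,b}(z_{j,a}+h_j+v_{j,b})$$
satisfies the hypothesis of Proposition \ref{roots}. Its degree exceeds that of $\Omega$ by $\sum\dim Y_j$, and the degree of $A'$ exceeds $d$ by the same amount. By \eqref{cauchy},
$$\deg_{A'}\bigl(P(E,U^\vee)\,c\bigr)=\deg_A(\Omega\,c)$$
for every $c\in A$ of complementary degree. The first assertion now follows from Proposition \ref{roots}(1). The second follows from Proposition \ref{roots}(2), by restricting the quadratic form to $A^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
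By Proposition \ref{pres} and Theorem \ref{HR}, the bundles $\E_j$ belong to a positive set on $A(\Delta)$. Apply Theorem \ref{schur} with all $h_j=0$.
\end{proof}

\subsection{Log-Concavity}

Let $s_\lambda^{[i]}$ be the part of degree $i$ of $s_\lambda(z_1+1,\dots,z_r+1)$, so that
$$s_\lambda(\E\langle h\rangle)=\sum_i s_\lambda^{[i]}(\E)\,h^{|\lambda|-i}.$$
These are the derived Schur polynomials of Ross and Toma. As in \cite{RT23a,RT23b}, we obtain log-concavity by taking a product with a projective space.

\begin{theorem}\label{logconcave}
Let $\Delta\subseteq\Sigma$ be a Lefschetz subfan of dimension $d$, let $\E$ be a globally generated tropical toric vector bundle, and let $\alpha$ be a nef class on $X$. For every partition $\lambda$, the sequence
$$b_i=\deg_\Delta\bigl(s_\lambda^{[i]}(\E)\,\alpha^{d-i}\bigr),\qquad 0\leq i\leq\min(d,|\lambda|),$$
is nonnegative and log-concave.
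\end{theorem}

\begin{proof}
Let $A_m=A(\Delta)\otimes H^{2*}(\PP^m,\R)$, and let $h$ be the hyperplane class. By Proposition \ref{pres}, Theorem \ref{HR} and Remark \ref{product}, Theorem \ref{schur} applies to $\E$ on $A_m$. For $m=|\lambda|-i$, it gives
$$b_i=\deg\bigl(s_\lambda(\E\langle h\rangle)\,\alpha^{d-i}\bigr)\geq0.$$

Now let $0<i<\min(d,|\lambda|)$ and $m=|\lambda|-i+1$. The class $\Omega=s_\lambda(\E\langle h\rangle)\,\alpha^{d-i-1}$ has degree $d+m-2$, and
$$\begin{bmatrix}\deg(\Omega\alpha^2)&\deg(\Omega\alpha h)\\ \deg(\Omega\alpha h)&\deg(\Omega h^2)\end{bmatrix}
=\begin{bmatrix}b_{i-1}&b_i\\ b_i&b_{i+1}\end{bmatrix}.$$
This matrix has nonnegative entries and, by Theorem \ref{schur}, at most one positive eigenvalue. Hence its determinant is at most zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take $\Delta=\Sigma$ and $\lambda=(1^r)$, where $r$ is the rank of $\E$. Then $s_\lambda^{[i]}(\E)=c_i(\E)$, so $b_i=a_i$ for $i\leq\min(d,r)$. For $i>r$ we have $a_i=0$, and the remaining inequalities are trivial.
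\end{proof}

\subsection{Matroids}

Let $M$ be a matroid of rank $r$ on $\{1,\dots,m\}$, and let $X$ be the permutohedral variety of dimension $m-1$. We identify $N_\R$ with the hyperplane $x_m=0$ in $\R^m$.

\begin{proof}[Proof of Corollary \ref{C}]
The equivariant Chern roots of $\mathcal S_M^\vee$ on a chamber are the coordinates indexed by the greedy basis of $M$ for that chamber \cite{BEST23}. Thus $\mathcal S_M^\vee$ has a presentation whose matroid is $M$ with its loops deleted, and whose linear map is the coordinate projection, up to a sign that depends on conventions. The class $\mathcal Q_M$ is obtained in the same way from the dual matroid, with the opposite sign. See also \cite[Theorems 1.6 and 1.8]{KM24}. A class of rank zero has trivial Chern classes and can be ignored. Our proofs used only the existence of presentations, so they apply to these classes.

If $M$ is connected, its Schubert coefficients are the numbers
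$$\deg s_\lambda(\mathcal S_M^\vee),\qquad|\lambda|=m-1,$$
where $\lambda$ lies in the $r\times(m-r)$ rectangle. When $M$ is represented by a subspace $L\subseteq\mathbb C^m$, they are the coefficients of the class of the torus orbit closure of $L$ in the Schubert basis of the Grassmannian. For every $M$, they are nonnegative by Theorem \ref{B}(1).
\end{proof}

\end{document}
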